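\documentclass[11pt,reqno,oneside]{amsart}
\usepackage{amssymb,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\O{\Omega}
\def\o{\omega}
\def\vfi{\varphi}
\def\e{\varepsilon}
\def\uu{{\bf u}}
\def\vv{{\bf v}}
\def\ww{{\bf w}}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[A compression technique]{A compression technique for sets of small measure\\ with applications to Korn's inequality\\ and the divergence problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\O\subset\R^n$ be an open set on which Korn's inequality holds in $L^p$. We prove, with no geometric or topological hypothesis, that $\O$ supports the sharp Sobolev embedding $W^{1,p}(\O)\subset L^{np/(n-p)}(\O)$ if $p<n$, and its usual substitutes if $p\geq n$. The constants depend only on $n$, $p$ and the constant in Korn's inequality. It follows that $\O$ has uniformly positive density at its boundary, and that the two classical forms of Korn's inequality are equivalent on every bounded domain. The proof flattens a set of small measure by solving a one-sided divergence problem on a chain of scales. As a second application, we show that a doubling measure on $\R^n$ supports a Poincar\'e or Korn inequality for some exponent if and only if it is an $A_\infty$ weight. Both results give necessary conditions for the weighted divergence problem.
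\end{abstract}
\maketitle

\section{Introduction}

The purpose of this paper is to prove that Korn's inequality implies Sobolev's inequality on every open set $\O\subset\R^n$. Let $1<p<\infty$, let $\e(\uu)$ be the symmetric part of the differential matrix $D\uu$, and suppose that
\begin{equation}\label{introK}
\|D\uu\|_{L^p(\O)}\leq K\left(\|\e(\uu)\|_{L^p(\O)}+\|\uu\|_{L^p(\O)}\right)\quad\text{for all }\uu\in W^{1,p}(\O)^n .
\end{equation}
We show that, if $p<n$ and $p^*=np/(n-p)$, every $\vfi\in W^{1,p}(\O)$ satisfies
\begin{equation}\label{introS}
\|\vfi\|_{L^{p^*}(\O)}\leq C(n,p,K)\,\|\vfi\|_{W^{1,p}(\O)} .
\end{equation}
For instance, $H^1(\O)\subset L^6(\O)$ for every three dimensional body on which the classical Korn inequality holds. For all $p$ we obtain $|\O\cap B(x,r)|\geq c\,r^n$ when $x\in\overline\O$ and $r\leq1$.

Let us recall the context. The divergence problem asks for a field $\uu\in W^{1,p}_0(\O)^n$ with $\di\uu=f$, for a given $f\in L^p(\O)$ of integral zero. It is solvable on John domains \cite{ADM}, and its solvability gives Korn's inequality by duality. Both properties fail on domains with external cusps, see \cite{ADL} and \cite{W}. For that reason one looks for weighted substitutes. L\'opez Garc\'\i a \cite{LG} obtained them on cuspidal, H\"older and arbitrary bounded domains by decomposing $f$ along a tree of subdomains. Here we study the opposite question: what do these inequalities force on the domain and on the weight?

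For the divergence problem with $p<n$, a Sobolev--Poincar\'e inequality follows by duality \cite{ADM}, because the solutions can be extended by zero. This argument is not available for \eqref{introK}, where there is no boundary condition. The closest earlier result is due to Jiang and Kauranen \cite{JK}. They proved that a bounded domain with the separation property of Buckley and Koskela \cite{BK} satisfies Korn's inequality only if it is a John domain; see \cite{JKK} for the divergence problem. They also showed that the John condition is not necessary without separation. The condition \eqref{introS} is necessary in all cases. We do not claim that it is sufficient.

For weights, the Muckenhoupt condition $A_p$ is sufficient for the divergence problem and for the Korn and Poincar\'e inequalities \cite{DRS}. Doubling measures that support a $p$-Poincar\'e inequality are called $p$-admissible (see \cite{HKM}). On the line they are exactly the $A_p$ weights \cite{BBK}. For $n\geq2$ they form a larger class, whose absolute continuity follows from the work of De Philippis, Marchese and Rindler \cite{DMR}, \cite{DR}. A related quantitative result in the plane is in \cite{BO}. We prove that every $p$-admissible measure is an $A_\infty$ weight. Thus $A_\infty$ is precisely the union of the admissible classes.

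Our technique uses several known ideas. Alberti, Cs\"ornyei and Preiss \cite{ACP} constructed uniformly small Lipschitz functions with large derivative on a given planar set of small measure. Cs\"ornyei and Jones have announced related results in higher dimensions, and Bate \cite{Ba} used small Lipschitz perturbations to collapse unrectifiable sets. Our Lemma \ref{onesided} combines transport onto a ball, as in the transport proof of the isoperimetric inequality, with the touching paraboloids of the Alexandrov--Bakelman--Pucci method. Its proof is short and may have been noticed elsewhere, so we claim no priority for it. The main step is its iteration over a chain of scales that vary from point to point.

\bigskip

The plan of the paper is as follows. Section \ref{prel} fixes the notation and collects known facts. Section \ref{technique} develops the compression technique. The last two sections contain the applications and do not depend on each other. In Section \ref{general} we prove the main result, Theorem \ref{KS}, on general domains. In Section \ref{weights} we treat doubling weights.

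\section{Preliminaries and notations}\label{prel}

Throughout, $n\geq2$, $1<p<\infty$ and $p'=p/(p-1)$. A domain is a connected open set. Balls are open, and $\lambda B$ is the ball concentric with $B$ whose radius is multiplied by $\lambda$. Matrices carry the Frobenius norm, $(D\uu)_{ik}=\partial_ku_i$ and $(a\otimes b)_{ik}=a_ib_k$.

A weight is a measurable function $\o:\O\to(0,\infty)$. As in \cite{LG}, we set $\|f\|_{L^p(\O,\o)}=\|f\o\|_{L^p(\O)}$. The space $W^{1,p}(\O,\o)$ consists of the $\vfi\in W^{1,1}_{loc}(\O)$ for which
\[\|\vfi\|^p_{W^{1,p}(\O,\o)}:=\|\vfi\|^p_{L^p(\O,\o)}+\|\nabla\vfi\|^p_{L^p(\O,\o)}<\infty .\]
We consider two forms of Korn's inequality, each required for all $\uu\in W^{1,p}(\O,\o)^n$:
\begin{align*}
(K)_{p,\o}:&\qquad \|D\uu\|_{L^p(\O,\o)}\leq K\left(\|\e(\uu)\|_{L^p(\O,\o)}+\|\uu\|_{L^p(\O,\o)}\right),\quad K\geq1,\\
(K')_{p,\o}:&\qquad \inf_{A\in\R^{n\times n}}\|D\uu-A\|_{L^p(\O,\o)}\leq K'\|\e(\uu)\|_{L^p(\O,\o)} .
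\end{align*}
We say that a bounded domain satisfies $(\di)_{p,\o}$ if $\o\in L^p_{loc}(\O)$, $1/\o\in L^{p'}(\O)$, and each $f\in L^p(\O,\o)$ of integral zero is the divergence of some $\vv\in W^{1,p}_0(\O,\o)^n$ with
\[\|D\vv\|_{L^p(\O,\o)}\leq C_{\di}\|f\|_{L^p(\O,\o)} .\]
Here $W^{1,p}_0(\O,\o)$ is the closure of $C_0^\infty(\O)$ in the norm on the left. The index $\o$ is omitted when $\o=1$.

The implications in the next lemma are well known. We include the proof because no regularity of $\O$ is assumed.

\begin{lemma}\label{standard} Let $\O$ be a bounded domain.
\begin{enumerate}
\item[(i)] $(\di)_{p,\o}$ implies $(K')_{p',1/\o}$, with $K'$ depending only on $n$ and $C_{\di}$.
\item[(ii)] If $\o\in L^p(\O)$ and $1/\o\in L^{p'}_{loc}(\O)$, then $(K')_{p,\o}$ implies $(K)_{p,\o}$ and
\[\inf_{c\in\R}\|\vfi-c\|_{L^p(\O,\o)}\leq (K'+1)\,{\rm diam}(\O)\,\|\nabla\vfi\|_{L^p(\O,\o)},\qquad \vfi\in W^{1,p}(\O,\o).\]
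\end{enumerate}
\end{lemma}

\begin{proof} (i) Let $W=D\uu-\e(\uu)$. In the sense of distributions, $\partial_kW_{ij}=\partial_j\e_{ik}(\uu)-\partial_i\e_{jk}(\uu)$. Hence
\[\int_\O W_{ij}\di\vv=\sum_k\int_\O\left(\e_{ik}(\uu)\,\partial_jv_k-\e_{jk}(\uu)\,\partial_iv_k\right)\]
for $\vv\in C_0^\infty(\O)^n$, and by density for $\vv\in W_0^{1,p}(\O,\o)^n$. The dual of $L^{p'}(\O,1/\o)$ modulo constants is the space of those $f\in L^p(\O,\o)$ which have integral zero. Solving $\di\vv=f$ therefore bounds the distance from $W_{ij}$ to the constants by a multiple of $\|\e(\uu)\|_{L^{p'}(\O,1/\o)}$.

(ii) Fix $\theta\in C_0^\infty(\O)$ with integral one. The identity
\[A=-\int_\O(D\uu-A)\,\theta-\int_\O\uu\otimes\nabla\theta\]
bounds $|A|$ and gives $(K)_{p,\o}$. Next, let $x_0\in\O$, $J=e_1\otimes e_2-e_2\otimes e_1$ and $\uu=\vfi\,J(x-x_0)$. Then $D\uu=\vfi J+J(x-x_0)\otimes\nabla\vfi$, so $|\e(\uu)|\leq{\rm diam}(\O)|\nabla\vfi|$. The Poincar\'e inequality is obtained from the entry $(1,2)$ of $D\uu-A$.
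\end{proof}

We will use two results from convex analysis.

\smallskip
{\bf Brenier's theorem} \cite{Br}. Let $E$ be a bounded Borel set with $|E|>0$ and let $B=B(0,h)$. There is a convex function $\psi$ such that
\begin{equation}\label{brenier}
\frac{|\{x\in E:\nabla\psi(x)\in Z\}|}{|E|}=\frac{|Z\cap B|}{|B|}\qquad\text{for every Borel set }Z .
\end{equation}
Replacing $\psi$ by the supremum of its supporting affine functions with slope in $B$, we may assume that it is finite and $h$-Lipschitz on $\R^n$.

\smallskip
{\bf Moreau's theorem} \cite{Mo}. Let $\Psi:\R^n\to\R$ be convex. For each $x$ there is exactly one point $F(x)$ with $x-F(x)\in\partial\Psi(F(x))$. Both $F$ and $\id-F$ are $1$-Lipschitz gradients of convex functions. In particular, $DF$ is symmetric and $0\leq DF\leq I$ almost everywhere.

\section{A compression technique for sets of small measure}\label{technique}

An example explains what we are looking for. Consider the strip $E=(0,1)\times(0,t)\subset\R^2$, with $t$ small. The function $f(x)=\min\{x_2,0\}+\max\{x_2-t,0\}$ differs from $x_2$ by at most $t$, and its gradient vanishes in $E$. For $g=g(x_1)$, the field
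\[\vv=g\,e_2+(f-x_2)\nabla g\]
equals $(-x_2g',g)$ in $E$. This is Kirchhoff's bending of a thin bar. Its rotation has size $|g'|$ and its strain is at most $t|g''|$, so the Korn constant of $E$ is large.

A general set of small measure need not look like a strip at any scale. It may, for example, lose a tiny fraction of its volume at each of many scales. We will nevertheless construct functions that play the role of $f$ on suitable balls. In this section $c$ and $C$ denote positive constants depending only on $n$.

\subsection{A one-sided divergence problem}

The equation $\di\ww=f$ with $f$ bounded has in general no Lipschitz solution (see \cite{BB}). The inequality $\di\ww\geq\chi_E$ behaves much better.

\begin{lemma}\label{onesided} Let $E\subset\R^n$ be a bounded Borel set, and let $h$ be the radius of a ball of measure $2|E|$. There is a $1$-Lipschitz map $\ww:\R^n\to\R^n$ with $|\ww|\leq h$ such that, almost everywhere, $D\ww$ is symmetric and
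\[0\leq D\ww\leq I,\qquad \di\ww\geq\chi_E .\]
Moreover, $F=\id-\ww$ maps $\R^n$ onto $\R^n$ and $|F(E)|=0$.
\end{lemma}

\begin{proof} If $|E|=0$ take $\ww=0$. Otherwise let $\psi$ be the $h$-Lipschitz convex function in \eqref{brenier}, and define
\[\Psi(y):=\max_{z\in\R^n}\left\{\psi(y+z)-\tfrac12|z|^2\right\}.\]
The maximum is attained because $\psi$ is Lipschitz. As a supremum of convex $h$-Lipschitz functions, $\Psi$ is convex and $h$-Lipschitz. Let $F$ be the map given by Moreau's theorem and put $\ww:=\id-F$. Then $|\ww|\leq h$, and $F^{-1}(y)=y+\partial\Psi(y)$ is never empty. It remains to prove that $|F(E)|=0$. Indeed, the area formula then gives $\det DF=0$ almost everywhere in $E$. At those points $1$ is an eigenvalue of $D\ww\geq0$, so $\di\ww\geq1$.

Consider the Borel set
\[\Gamma:=\{x:\ \psi\text{ is differentiable at }x\text{ and }\nabla\psi(x)=\ww(x)\}.\]
Fix $y$, let $z$ attain the maximum in $\Psi(y)$, and put $x=y+z$. The convex function $\psi$ is touched from above at $x$ by a paraboloid whose gradient at $x$ is $z$. Hence $\psi$ is differentiable at $x$ and $\nabla\psi(x)=z$. For every $y'$,
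\[\Psi(y')\geq\psi(y'+z)-\tfrac12|z|^2\geq\Psi(y)+z\cdot(y'-y).\]
Thus $z\in\partial\Psi(y)$, which means that $F(x)=y$ and $\ww(x)=z$. So every fiber $F^{-1}(y)$ meets $\Gamma$. For almost every $y$ the function $\Psi$ is differentiable at $y$ and the fiber is a single point. Therefore
\[|F(\R^n\setminus\Gamma)|=0 .\]

Finally, let $A=E\cap\Gamma$. On $A$ the map $\nabla\psi$ agrees with the $1$-Lipschitz map $\ww$, so \eqref{brenier} gives
\[\frac{|A|}{|E|}\leq\frac{|\ww(A)|}{2|E|}\leq\frac{|A|}{2|E|}.\]
Hence $|A|=0$. Since $F$ is Lipschitz, $|F(A)|=0$, and so $|F(E)|=0$.
\end{proof}

We record a by-product which is not used later. It answers a question of Laczkovich. The planar case is due to Preiss (see \cite{ACP} and \cite{Ma}). We do not know a published proof for $n\geq3$, although the reservation on priority made in the introduction applies here too.

\begin{corollary} Every measurable set $A\subset\R^n$ with $|A|>0$ can be mapped onto a closed ball by a Lipschitz map.
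\end{corollary}

\begin{proof} Take a compact set $A_0\subset A$ of positive measure and a density point $x_0$ of $A_0$. For small $r$, the set $E=B(x_0,r)\setminus A_0$ has $h<r/2$ in Lemma \ref{onesided}. Then $B(x_0,r/2)\subset F(B(x_0,r))\subset F(A_0)\cup F(E)$. Since $F(A_0)$ is compact and $|F(E)|=0$, the closure of $B(x_0,r/2)$ lies in $F(A_0)$. Compose $F$ with the nearest point projection onto that closed ball.
\end{proof}

\subsection{Compression on a chain of open sets}

The map $F$ collapses one direction at almost every point of $E$. That direction may oscillate on scales much smaller than $h$, so a single use of Lemma \ref{onesided} does not produce the function $f$ of the example. We need to iterate a localized and regularized version of it.

\begin{lemma}\label{step} There is $\delta_0=\delta_0(n)\in(0,\frac12)$ with the following property. Let $0<\delta\leq\delta_0$, let $U$ be a nonempty open set of finite measure, and let $U^*$ be the union of all balls $B$ with $|U\cap B|>\delta^{4n}|B|$. Denote by $d$ and $d^*$ the distances to $\R^n\setminus U$ and $\R^n\setminus U^*$. Then
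\begin{equation}\label{enlarge}
U\subset U^*,\qquad |U^*|\leq3^n\delta^{-4n}|U|,\qquad d\leq2\delta^4d^* .
\end{equation}
Moreover, there are a map $G:\R^n\to\R^n$, smooth in $U$, and a smooth field $S$ of symmetric matrices on $U$, such that
\begin{equation}\label{Gglobal}
\Lip G\leq1+C\delta,\qquad |G(x)-x|\leq C\delta^4d^*(x)\quad\text{for }x\in\R^n,
\end{equation}
and, in $U$,
\begin{equation}\label{Glocal}
0\leq S\leq I,\qquad \tr S\geq1,\qquad |DS|\leq\frac{C}{\delta d},\qquad |DG-(I-S)|\leq C\delta .
\end{equation}
\end{lemma}

\begin{proof} The inclusion is clear, and the bound for $|U^*|$ is the weak $(1,1)$ inequality for the uncentered maximal function. If $x\in U^*$, the ball $B(x,2d^*(x))$ is not contained in $U^*$. Hence
\begin{equation}\label{lowdensity}
|U\cap B(x,2d^*(x))|\leq\delta^{4n}|B(x,2d^*(x))| .
\end{equation}
The set on the left contains $B(x,d(x))$, which completes the proof of \eqref{enlarge}.

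Let $\{\theta_i\}$ be a Whitney partition of unity on $U^*$ (see \cite[Chapter VI]{St}). The $\theta_i$ are smooth and nonnegative, and their supports have bounded overlap. There are points $y_i$ such that the support of $\theta_i$ lies in $B(y_i,d^*(y_i))$, the function $d^*$ is comparable to $d^*(y_i)$ on that support, and $|\nabla\theta_i|\leq C/d^*(y_i)$. Let $\ww_i$ be given by Lemma \ref{onesided} for the set $U\cap B(y_i,d^*(y_i))$. By \eqref{lowdensity}, $|\ww_i|\leq C\delta^4d^*(y_i)$. Define
\[\ww:=\sum_i\theta_i\ww_i,\qquad T:=\sum_i\theta_iD\ww_i ,\]
both equal to zero outside $U^*$. Then $|\ww|\leq C\delta^4d^*$ on $\R^n$, and $|D\ww-T|\leq C\delta^4$ almost everywhere in $U^*$. It follows that $\ww$ is Lipschitz on $\R^n$ and that the last inequality holds almost everywhere in $\R^n$. The matrix $T$ is symmetric with $0\leq T\leq I$, and $\tr T\geq1$ almost everywhere in $U$. In particular, $\Lip(\id-\ww)\leq1+C\delta^4$.

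Let $\varrho$ be a regularized distance for $U$ (see \cite[Chapter VI]{St}). It is smooth in $U$, and satisfies $cd\leq\varrho\leq d$ and $\Lip\varrho\leq C$ on $\R^n$. Fix an even function $0\leq\eta\in C_0^\infty(B(0,1))$ with integral one, and set
\begin{align*}
G(x)&:=\int(\id-\ww)(x+\delta\varrho(x)z)\,\eta(z)\,dz=x-\int\ww(x+\delta\varrho(x)z)\,\eta(z)\,dz,\\
S(x)&:=\int T(x+\delta\varrho(x)z)\,\eta(z)\,dz\qquad(x\in U).
\end{align*}
The two expressions for $G$ give the two estimates in \eqref{Gglobal}. For $x\in U$, these integrals are averages against the kernel
\[k(x,y)=(\delta\varrho(x))^{-n}\,\eta\Big(\frac{y-x}{\delta\varrho(x)}\Big).\]
This kernel is smooth, is supported in $y\in U$, and satisfies $\int|\nabla_xk(x,y)|\,dy\leq C/(\delta d(x))$. This proves the smoothness of $G$ and $S$ and the first three assertions in \eqref{Glocal}. The fourth follows from
\[DG(x)=I-\int D\ww(x+\delta\varrho(x)z)\,\big(I+\delta\,z\otimes\nabla\varrho(x)\big)\,\eta(z)\,dz .\qedhere\]
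\end{proof}

\begin{theorem}[Compression technique]\label{compression} Given $\tau\in(0,1)$, there is $\Lambda=\Lambda(n,\tau)$ with the following property. Let $E\subset\R^n$ be a nonempty open set of finite measure and let $\mu$ be a finite Borel measure on $E$. Then there are countably many balls $B_j=B(x_j,r_j)$, unit vectors $\xi_j$, and $2$-Lipschitz functions $f_j:\R^n\to\R$, smooth in $E$, such that:
\begin{enumerate}
\item[{\bf (a)}] $E\subset\bigcup_jB_j$, $\ r_j\leq\Lambda|E|^{1/n}$, and $\sum_j\chi_{2B_j}\leq N$, where $N=N(n)$;
\item[{\bf (b)}] $|f_j(x)-\xi_j\cdot x|\leq\tau r_j$ for $x\in2B_j$;
\item[{\bf (c)}] $\displaystyle\sum_j\int_{2B_j\cap E}|\nabla f_j|\,d\mu\leq\tau\mu(E)$.
\end{enumerate}
\end{theorem}

\begin{proof} Let $\delta\leq\delta_0$ be small; it is fixed at the end. Put $U_0=E$ and $U_{k+1}=U_k^*$. Let $d_k$ be the distance to $\R^n\setminus U_k$, and let $G_k$ and $S_k$ be given by Lemma \ref{step} for $U_k$. Define
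\[F_0:=\id,\qquad F_{k+1}:=G_k\circ F_k .\]
By \eqref{Gglobal} there is an integer $m$, with $c/\delta\leq m\leq1/\delta$, such that $\Lip F_k\leq2$ for all $k\leq m$.

We claim that
\begin{equation}\label{displacement}
|F_k(x)-x|\leq\delta^3d_k(x)\qquad\text{for all }x\in\R^n .
\end{equation}
This is clear for $k=0$. If it holds for $k$, then $d_{k+1}(F_k(x))\leq2d_{k+1}(x)$. By \eqref{enlarge} and \eqref{Gglobal},
\[|F_{k+1}(x)-x|\leq(2\delta^7+2C\delta^4)\,d_{k+1}(x)\leq\delta^3d_{k+1}(x)\]
when $\delta$ is small, which proves the claim. In particular $F_k(E)\subset U_k$, and by induction every $F_k$ is smooth in $E$. We also note that the bound for $DS_k$ gives
\begin{equation}\label{slow}
|S_k(y)-S_k(x)|\leq C\delta\qquad\text{if }x\in U_k\text{ and }|y-x|\leq2\delta^2d_k(x).
\end{equation}

Write $M_k=DF_k$. For $x\in E$ and $k<m$, the chain rule together with \eqref{Glocal}, \eqref{displacement} and \eqref{slow} yields
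\[|M_{k+1}(x)-(I-S_k(x))M_k(x)|\leq C\delta .\]
Since $0\leq S_k\leq I$, we have $(I-S_k)^2+S_k^2\leq I$. Consequently,
\[|M_{k+1}|^2\leq|M_k|^2-|S_kM_k|^2+C\delta\qquad\text{in }E .\]
Adding these inequalities and using $|M_0|^2=n$, we get
\[\sum_{k<m}|S_kM_k|^2\leq n+Cm\delta\leq C\qquad\text{in }E .\]
By the Cauchy--Schwarz inequality, $m^{-1}\sum_{k<m}|S_kM_k|\leq C\sqrt\delta$ in $E$. Hence there is $k<m$ for which
\begin{equation}\label{goodk}
\int_E|S_kM_k|\,d\mu\leq C\sqrt\delta\,\mu(E).
\end{equation}
We fix this $k$.

By Vitali's covering lemma there are points $x_j\in E$ such that the balls $B_j=B(x_j,r_j)$, with $r_j=\delta^2d_k(x_j)$, cover $E$, and the balls $\frac15B_j$ are pairwise disjoint. If $x\in2B_j$, then $\frac12d_k(x)\leq d_k(x_j)\leq2d_k(x)$. A comparison of volumes therefore bounds the overlap of the balls $2B_j$ by a constant $N(n)$. By \eqref{enlarge},
\[r_j\leq C|U_k|^{1/n}\leq C(3\delta^{-4})^{1/\delta}|E|^{1/n}=:\Lambda|E|^{1/n}.\]
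This proves {\bf (a)}.

As $\tr S_k(x_j)\geq1$, the matrix $S_k(x_j)$ has a unit eigenvector $\xi_j$ whose eigenvalue is at least $1/n$. Define $f_j:=\xi_j\cdot F_k$. By \eqref{displacement},
\[|f_j(x)-\xi_j\cdot x|\leq2\delta r_j\qquad\text{for }x\in2B_j .\]
For $x\in2B_j\cap E$, estimate \eqref{slow} gives
\[|\nabla f_j(x)|=|M_k(x)^T\xi_j|\leq n\,|S_k(x_j)M_k(x)|\leq n\,|S_k(x)M_k(x)|+C\delta .\]
By \eqref{goodk} and the bounded overlap, the sum in {\bf (c)} is at most $C\sqrt\delta\,\mu(E)$. Taking $\delta=c\tau^2$ with $c$ small gives {\bf (b)} and {\bf (c)}.
\end{proof}

\section{Korn and Sobolev inequalities on general domains}\label{general}

We first derive an inequality of Faber--Krahn type. It holds for every weight, with a constant that does not depend on the weight.

\begin{theorem}\label{FK} Let $\O\subset\R^n$ be an arbitrary open set and $\o$ a weight for which $(K)_{p,\o}$ holds. If $\vfi\in W^{1,p}(\O,\o)$ and the set $\{\vfi\neq0\}$ has finite Lebesgue measure, then
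\begin{equation}\label{FKineq}
\|\vfi\|_{L^p(\O,\o)}\leq C\,|\{\vfi\neq0\}|^{1/n}\,\|\vfi\|_{W^{1,p}(\O,\o)},
\end{equation}
where $C$ depends only on $n$, $p$ and $K$.
\end{theorem}

\begin{proof} We may assume that $|\{\vfi\neq0\}|>0$. Take an open set $E\supset\{\vfi\neq0\}$ with $|E|\leq2|\{\vfi\neq0\}|$. Apply Theorem \ref{compression} to $E$ and $d\mu=|\vfi\o|^p\chi_\O\,dx$, with $\tau$ to be chosen.

Fix $\theta\in C_0^\infty(B(0,2))$ equal to one on $B(0,1)$. For each $j$ choose a unit vector $\zeta_j$ orthogonal to $\xi_j$, and define
\[g_j(x):=\theta\Big(\frac{x-x_j}{r_j}\Big)\,\zeta_j\cdot(x-x_j),\qquad \vv_j:=g_j\,\xi_j+(f_j-\xi_j\cdot x)\nabla g_j .\]
The field $\vv_j$ is Lipschitz and supported in $2B_j$. Its differential is
\[D\vv_j=\big(\xi_j\otimes\nabla g_j-\nabla g_j\otimes\xi_j\big)+\nabla g_j\otimes\nabla f_j+(f_j-\xi_j\cdot x)\,D^2g_j .\]
The first term is skew-symmetric, so {\bf (b)} gives
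\[|\vv_j|\leq C_nr_j,\qquad |\e(\vv_j)|\leq C_n(|\nabla f_j|+\tau).\]
On $B_j$ we have $\nabla g_j=\zeta_j$ and $D^2g_j=0$. Thus $\xi_j\cdot(D\vv_j\,\zeta_j)=1$, and $|D\vv_j|\geq1$ there.

The field $\uu_j=\vfi\vv_j$ belongs to $W^{1,p}(\O,\o)^n$, and
\[|\vfi|\chi_{B_j}\leq|D\uu_j|+|\vv_j||\nabla\vfi|,\qquad |\e(\uu_j)|\leq|\vfi||\e(\vv_j)|+|\vv_j||\nabla\vfi| .\]
We apply $(K)_{p,\o}$ to $\uu_j$. Since $|\nabla f_j|+\tau\leq3$ and $K\geq1$, we obtain
\[\mu(B_j\cap E)\leq C_{n,p}K^p\left(\int_{2B_j\cap E}(|\nabla f_j|+\tau)\,d\mu+r_j^p\int_{2B_j\cap\O}(|\nabla\vfi|^p+|\vfi|^p)\,\o^p\right).\]
Summing over $j$ and using {\bf (a)} and {\bf (c)},
\[\mu(E)\leq C_1K^p\left(\tau\mu(E)+\Lambda^p|E|^{p/n}\|\vfi\|^p_{W^{1,p}(\O,\o)}\right),\]
where $C_1=C_1(n,p)\geq1$ does not depend on $\tau$. Since $\mu(E)=\|\vfi\|^p_{L^p(\O,\o)}$ is finite, the choice $\tau=(2C_1K^p)^{-1}$ proves \eqref{FKineq}.
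\end{proof}

We can now prove the main result. For $x\in\O$, let $d_\O(x,y)$ be the infimum of the lengths of the curves joining $x$ to $y$ in $\O$, and let $B_\O(x,r)=\{y\in\O:d_\O(x,y)<r\}$.

\begin{theorem}[Korn implies Sobolev]\label{KS} Let $\O\subset\R^n$ be an arbitrary open set satisfying $(K)_p$. There are positive constants $c$ and $C$, depending only on $n$, $p$ and $K$, such that whenever $\|\vfi\|_{W^{1,p}(\O)}\leq1$:
\begin{enumerate}
\item[(i)] if $p<n$, then $\|\vfi\|_{L^{p^*}(\O)}\leq C$;
\item[(ii)] if $p=n$, then $\int_A\exp\big(c|\vfi|^{n/(n-1)}\big)\leq C$ for every measurable $A\subset\O$ with $|A|\leq1$;
\item[(iii)] if $p>n$, then $\|\vfi\|_{L^\infty(\O)}\leq C$.
\end{enumerate}
Moreover,
\begin{equation}\label{density}
|B_\O(x,r)|\geq c\,r^n\qquad\text{for all }x\in\O\text{ and }0<r\leq1 .
\end{equation}
In particular $|\partial\O|=0$, and $\O$ is bounded if its measure is finite.
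\end{theorem}

\begin{proof} We use Maz'ya's truncation method \cite{Mz}. We may assume that $\vfi\geq0$. Let $\vfi^*$ be its decreasing rearrangement. For $k\geq0$ put
\[t_k=\vfi^*(2^{-k}),\qquad \vfi_k=\min\{(\vfi-t_k)_+,\,t_{k+1}-t_k\},\qquad \beta_k=\|\vfi_k\|_{W^{1,p}(\O)} .\]
Then $t_0\leq1$. Also $\sum_k\beta_k^p\leq1$, because $\sum_k\vfi_k\leq\vfi$ and the gradients $\nabla\vfi_k$ are restrictions of $\nabla\vfi$ to disjoint sets. We have $|\{\vfi_k\neq0\}|\leq2^{-k}$. If $t_{k+1}>t_k$, then $\vfi_k=t_{k+1}-t_k$ on a set of measure at least $2^{-k-1}$. Hence \eqref{FKineq} gives
\begin{equation}\label{increments}
t_{k+1}-t_k\leq C\,2^{k(1/p-1/n)}\beta_k .
\end{equation}

If $p>n$, summing \eqref{increments} shows that $\sup_kt_k\leq C$, which is (iii). If $p=n$, H\"older's inequality gives $t_k\leq C(k+1)^{1-1/n}$. The integral in (ii) is then at most $\sum_{k\geq1}2^{-k}\exp(c\,t_k^{n/(n-1)})$, which is bounded when $c$ is small. If $p<n$, then
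\[2^{-k/p^*}t_k\leq2^{-k/p^*}+C\sum_{i<k}2^{-(k-i)/p^*}\beta_i .\]
By Young's inequality the sequence on the left is bounded in $\ell^p$, hence in $\ell^{p^*}$. Thus $\int_0^1(\vfi^*)^{p^*}\leq C$. Since $\int_1^\infty(\vfi^*)^{p^*}\leq t_0^{p^*-p}\int_\O\vfi^p\leq1$, we obtain (i).

To prove \eqref{density}, put $a(r)=r^{-n}|B_\O(x,r)|$. The function $(r-d_\O(x,\cdot))_+$ is locally $1$-Lipschitz, vanishes outside $B_\O(x,r)$, and is at least $r/2$ on $B_\O(x,r/2)$. For $r\leq1$, inequality \eqref{FKineq} applied to this function gives
\[a(r/2)\leq C_2\,a(r)^{1+p/n}.\]
If $C_2\,a(r)^{p/n}\leq\frac12$, iteration shows that $a(2^{-k}r)\to0$. This is impossible because $x$ is an interior point, so \eqref{density} holds.

It follows that $|\O\cap B(x,r)|\geq c(r/2)^n$ for $x\in\overline\O$ and $r\leq1$. Hence $\partial\O$ has no density points, and $|\partial\O|=0$. Finally, an unbounded $\O$ would contain infinitely many disjoint sets $B_\O(x,1)$, so its measure would be infinite.
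\end{proof}

The usual derivation of $(K')_p$ from $(K)_p$ assumes Rellich's theorem on $\O$. That hypothesis turns out to be automatic.

\begin{corollary}\label{equivalence} On every bounded domain $\O$, the inequalities $(K)_p$ and $(K')_p$ are equivalent. If they hold, the embedding $W^{1,p}(\O)\subset L^p(\O)$ is compact. If in addition $p<n$, then
\[\inf_{c\in\R}\|\vfi-c\|_{L^{p^*}(\O)}\leq C\|\nabla\vfi\|_{L^p(\O)},\qquad \inf_{{\bf r}\in\mathcal R}\|\uu-{\bf r}\|_{L^{p^*}(\O)}\leq C\|\e(\uu)\|_{L^p(\O)}\]
for all $\vfi\in W^{1,p}(\O)$ and $\uu\in W^{1,p}(\O)^n$. Here $\mathcal R$ is the space of infinitesimal rigid motions and $C=C(\O,p)$.
\end{corollary}

\begin{proof} By Lemma \ref{standard}, $(K')_p$ implies $(K)_p$. Assume $(K)_p$. By Theorem \ref{KS}, a bounded sequence in $W^{1,p}(\O)$ is bounded in $L^q(\O)$ for some $q>p$. It has a subsequence converging in $L^p_{loc}(\O)$, and therefore in $L^p(\O)$. This proves compactness. We claim that
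\begin{equation}\label{rigid}
\inf_{{\bf r}\in\mathcal R}\|\uu-{\bf r}\|_{W^{1,p}(\O)}\leq C\|\e(\uu)\|_{L^p(\O)} .
\end{equation}
Otherwise there is a bounded sequence $\uu_k$ in $W^{1,p}(\O)^n$, at distance one from $\mathcal R$, with $\e(\uu_k)\to0$ in $L^p$. A subsequence converges in $L^p$, and by $(K)_p$ it converges in $W^{1,p}$. Its limit has zero strain, so it belongs to $\mathcal R$ because $\O$ is connected. This contradiction proves \eqref{rigid}, and hence $(K')_p$. The last two estimates follow from Theorem \ref{KS}, combined with Lemma \ref{standard}(ii) and \eqref{rigid} respectively.
\end{proof}

For $p<n$, Corollary \ref{equivalence} and the theorem of \cite{BK} recover the necessity of the John condition under separation, proved in \cite{JK}.

\subsection{An application: Divergence problem on thin domains}

In the estimates of \cite{LG} for cuspidal and H\"older domains, the weights on the two sides are different. We show that a single point of density zero, whatever its shape, prevents the use of one weight of polynomial type on both sides.

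\begin{corollary} Let $\O$ be a bounded domain with a point $x_0\in\partial\O$ such that $|\O\cap B(x_0,r)|=o(r^n)$ as $r\to0$. If $(\di)_{p,\o}$ holds, then
\[V(r):=\int_{\O\cap B(x_0,r)}\o^{-p'}=O(r^s)\quad\text{as }r\to0,\text{ for every }s>0 .\]
In particular, if $\O$ is also a H\"older-$\alpha$ domain and $d$ is the distance to $\partial\O$, then $(\di)_{p,d^{-\kappa}}$ fails for every $\kappa\geq0$.
\end{corollary}

\begin{proof} By Lemma \ref{standard}, $(K)_{p',1/\o}$ holds. Theorem \ref{FK}, applied to $(r-|x-x_0|)_+$ with $r\leq1$, gives
\[V(r/2)\leq C\left(r^{-n}|\O\cap B(x_0,r)|\right)^{p'/n}V(r).\]
Given $s$, we thus have $V(r/2)\leq2^{-s}V(r)$ for all small $r$, and the first assertion follows by iteration. In a H\"older-$\alpha$ domain the set $\O\cap B(x_0,r)$ contains a ball of radius $cr^{1/\alpha}$. For $\o=d^{-\kappa}$ this gives $V(r)\geq cr^{(n+\kappa p')/\alpha}$, which contradicts the first assertion.
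\end{proof}

\section{Poincar\'e and Korn inequalities and the divergence problem with doubling weights}\label{weights}

A Borel measure $\mu$ on $\R^n$ is {\bf doubling} if $0<\mu(2B)\leq C_\mu\,\mu(B)<\infty$ for all balls $B$. A function $w>0$ belongs to $A_p$ if
\[\sup_B\Big(\fint_Bw\Big)\Big(\fint_Bw^{1-p'}\Big)^{p-1}<\infty,\]
and $A_\infty$ is the union of the classes $A_p$. We use three published results.
\begin{enumerate}
\item[{\bf (1)}] (Coifman and Fefferman \cite{CF}.) Let $\mu$ be doubling. Suppose there are $\alpha,\beta\in(0,1)$ such that $\mu(Z)\leq\beta\mu(Q)$ whenever $Z$ is a Borel subset of a cube $Q$ with $|Z|<\alpha|Q|$. Then $d\mu=w\,dx$ with $w\in A_\infty$.
\item[{\bf (2)}] (See \cite[Chapter IV]{GR}.) If $w$ and $w^{1-p'}$ belong to $A_\infty$, then $w\in A_p$.
\item[{\bf (3)}] (Diening, R\r{u}\v{z}i\v{c}ka and Schumacher \cite{DRS}.) If $\o^p\in A_p$, then $(\di)_{p,\o}$ holds on all balls with a uniform constant.
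\end{enumerate}

\begin{theorem}[Admissible measures are $A_\infty$ weights]\label{Ainfty} For a doubling measure $\mu$ on $\R^n$ the following are equivalent.
\begin{enumerate}
\item[(i)] $d\mu=w\,dx$ with $w\in A_\infty$.
\item[(ii)] There are $p\in(1,\infty)$ and $C$ such that, for all balls $B$ and all $\uu\in C^\infty(\R^n)^n$,
\[\inf_{A\in\R^{n\times n}}\int_B|D\uu-A|^p\,d\mu\leq C\int_B|\e(\uu)|^p\,d\mu .\]
\item[(iii)] There are $p\in(1,\infty)$ and $C_P$ such that, for all balls $B=B(x,r)$ and all $\vfi\in C^\infty(\R^n)$,
\[\inf_{c\in\R}\fint_B|\vfi-c|\,d\mu\leq C_P\,r\Big(\fint_B|\nabla\vfi|^p\,d\mu\Big)^{1/p}.\]
\end{enumerate}
\end{theorem}

\begin{proof} Assume (i). Take $p$ with $w\in A_p$ and put $\o=w^{1/p}$. Then $\o^{-p'}\in A_{p'}$, so by {\bf (3)} the property $(\di)_{p',1/\o}$ holds uniformly on balls. Lemma \ref{standard}(i) gives (ii). That (ii) implies (iii) follows from the test field used in Lemma \ref{standard}(ii) and H\"older's inequality.

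Assume (iii). We verify the hypothesis of {\bf (1)}. The constants $c$ and $C$ below depend only on $n$, $p$, $C_\mu$ and $C_P$. Let $Q$ be a cube, let $B$ be its inscribed ball, of radius $R$, and let $Z\subset Q$ be a Borel set with $|Z|<\alpha|Q|$. Take a nonempty open set $E\supset Z$ with $|E|<\alpha|Q|$. Apply Theorem \ref{compression} to $E$ and to the restriction of $\mu$ to $E\cap B$, with $\tau\leq\frac18$ to be chosen. We take $\alpha=\alpha(n,\tau)$ so small that every $r_j$ is at most $R/4$. Let $\mathcal J$ be the set of those $j$ for which $B_j$ meets $\frac12B$. Then $B_j\subset B$ for $j\in\mathcal J$.

Consider the balls $B_j^\pm=B(x_j\pm\frac12r_j\xi_j,\frac14r_j)\subset B_j$. By {\bf (b)}, we have $\pm(f_j-\xi_j\cdot x_j)\geq r_j/8$ on $B_j^\pm$. Thus, for any $t\in\R$, the inequality $|f_j-t|\geq r_j/8$ holds on one of these two balls. By the doubling property,
\[\inf_{t\in\R}\fint_{B_j}|f_j-t|\,d\mu\geq c\,r_j .\]
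We apply (iii) on $B_j$ to mollifications of $f_j$. They converge uniformly to $f_j$. Their gradients are bounded by $2$, and converge to $\nabla f_j$ at every point of $E$. In the limit we get
\[\mu(B_j)\leq C\int_{B_j\cap E}|\nabla f_j|\,d\mu+C\mu(B_j\setminus E).\]
Summing over $j\in\mathcal J$ and using {\bf (a)} and {\bf (c)},
\[\mu(E\cap\tfrac12B)\leq C\tau\mu(B)+C\mu(B\setminus E).\]
Therefore
\[\mu(B)\leq C_\mu\,\mu(\tfrac12B)\leq C_3\tau\mu(B)+C_3\,\mu(B\setminus E),\]
where $C_3$ does not depend on $\tau$. Fix $\tau\leq1/(2C_3)$. Then
\[\mu(Q\setminus Z)\geq\mu(B\setminus E)\geq\frac{\mu(B)}{2C_3}\geq c\,\mu(Q),\]
and {\bf (1)} gives (i).
\end{proof}

We finish with a converse to the weighted results of \cite{DRS}.

\begin{corollary} Let $\o$ be a weight on $\R^n$ such that $\o^p\,dx$ and $\o^{-p'}dx$ are doubling.
\begin{enumerate}
\item[(i)] If $(\di)_{p,\o}$ holds on all balls with a uniform constant, then $\o^{-p'}\in A_\infty$.
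\item[(ii)] Both $(\di)_{p,\o}$ and $(K')_{p,\o}$ hold on all balls with uniform constants if and only if $\o^p\in A_p$.
\end{enumerate}
\end{corollary}

\begin{proof} By Lemma \ref{standard}(i), the hypothesis in (i) gives $(K')_{p',1/\o}$ uniformly on balls, and Theorem \ref{Ainfty} applies. If $(K')_{p,\o}$ also holds uniformly, the same theorem gives $\o^p\in A_\infty$, so $\o^p\in A_p$ by {\bf (2)}. Conversely, let $\o^p\in A_p$. Then {\bf (3)} gives both $(\di)_{p,\o}$ and $(\di)_{p',1/\o}$ uniformly on balls, and the latter implies $(K')_{p,\o}$ by Lemma \ref{standard}(i).
\end{proof}

\end{document}
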